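\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{defi}{Definition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{known}{Theorem A}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\BEC}{\mathrm{BEC}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}

\title{Optimal Scaling Exponent of Ar{\i}kan's Transform on the Erasure Channel under Reordered Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent On the binary erasure channel, polar codes need a block length of about $G^{-3.627}$ to operate at gap $G$ from capacity, whereas $G^{-2}$ is optimal. It is known that a fixed list size under MAP decoding, or a fixed number of helps from a genie under successive cancellation, leaves the scaling exponent unchanged. Polar-like codes that approach the exponent $2$ have so far replaced Ar{\i}kan's $2\times2$ kernel by large unstructured ones. This paper shows that the kernel can stay. For every $\mu>2$ and every erasure probability, there are a set of frozen bits and a decoding order for Ar{\i}kan's original transform such that successive cancellation decoding reaches gap $G$ at block length $N=O(G^{-\mu})$. The frozen bits are zero, no list or outer code is used, and encoding and decoding take $O(N\log\log N)$ operations. The proof rests on a correlation inequality for the Plotkin construction. This inequality transfers a recent scaling theorem for Reed--Muller codes, which exist only at isolated rates, to every rate. It also shows that, at most erasure probabilities, decoding by decreasing degree leaves only $N^{1/2+o(1)}$ synthetic channels unpolarized.
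\end{abstract}

\section{Introduction}

{\bf\em Scaling Exponent.} Fix a channel of capacity $C$ and a target block error probability $P_e<1/2$. A family of codes achieves \emph{scaling exponent} $\mu$ if a block length $N=O((C-R)^{-\mu})$ suffices to transmit at rate $R$. On a channel with positive dispersion, such as the binary erasure channel $\BEC(\varepsilon)$, no family achieves $\mu<2$, and random codes achieve $\mu=2$ \cite{strassen,ppv}.

Polar codes \cite{arikan} are spanned by rows of the matrix
\[
G_N=\begin{bmatrix}1&0\\1&1\end{bmatrix}^{\otimes n},\qquad N=2^n,
\]
and achieve capacity under successive cancellation (SC) decoding with complexity $O(N\log N)$. Their weak point is the speed at which they do so. For the BEC, their scaling exponent is estimated as $3.627$ \cite{kmtu}, and the bounds of \cite{hau,unified} place it between $3.55$ and $3.64$.

{\bf\em List Decoding.} The success of list decoding at short lengths \cite{talvardy} raised the hope that a better decoder could remove this weakness. Mondelli, Hassani, and Urbanke \cite{mhu} examined the question and gave two negative answers. Under MAP decoding, a list of fixed size does not change the scaling exponent. Under SC decoding over the BEC, neither does a fixed number of helps from a genie.

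{\bf\em Changing the Transform.} The exponent can be brought arbitrarily close to $2$ by giving up $G_N$. This was proved for the BEC in \cite{fhmv} and for general channels in \cite{gry,wd1}. In these works the $2\times2$ kernel is replaced by large matrices that are drawn at random or found by search. The resulting codes are not, in general, spanned by rows of $G_N$.

{\bf\em Changing the Order: Reed--Muller Codes.} If $G_N$ is kept, two design choices remain: which rows are frozen, and in which order the decoder visits the rows. The first was explored in \cite{polartorm} by interpolating between polar and Reed--Muller (RM) codes. The second was explored in \cite{buzaglo}, where permuting the rows of a small Kronecker power was found to lower the exponent moderately. Abbe and Ye \cite{abbeye} proved that the synthetic channels also polarize when the rows are sorted by weight. Tensor products of RM codes achieve capacity with quasilinear decoding \cite{ass}. None of these results gives an exponent close to $2$.

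RM codes themselves achieve the capacity of the BEC \cite{kkmpsu}, and their block error probability has a transition of width $N^{-1/2+o(1)}$ \cite{hkopu}. A recent preprint \cite{rmbec} locates this transition within $N^{-1/2+o(1)}$ of capacity. That result concerns MAP decoding, for which no quasilinear algorithm is known. It also does not directly provide a good kernel. Consecutive RM rates are about $1/\sqrt{n}$ apart, so at a typical erasure probability it leaves about $N/\sqrt{n}$ rows unclassified, where $N^{1/2+o(1)}$ is required.

{\bf\em Contribution of the Present Work.} We prove that, over the BEC, the frozen set and the decoding order are enough to achieve every scaling exponent larger than $2$. The code is spanned by rows of $G_N$. The decoder is an SC decoder that visits these rows in a permuted order, and its complexity is $O(N\log\log N)$.

The main step is a \em{}\emph{}\normalfont\emph{Plotkin ladder}. We show that the Plotkin sum of two codes can divide the erasures between its components at no cost, in any proportion between the even split and Ar{\i}kan's split. Assigning one half of the block to an RM code, and repeating on the other half, then matches any erasure probability and leaves only about $\sqrt{N}$ rows unclassified. The theorem of \cite{rmbec} is used as a black box, and it is stated below as Theorem~A.

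The remaining tools are known. Channel-dependent kernels appear in \cite{yebarg,gry}, potential functions in \cite{hau,unified}, and the pruning that gives complexity $O(N\log\log N)$ in \cite{wd2}. All our results are for the erasure channel. We do not prove their analogues for other channels.

{\bf\em Organization.} The main statements are collected in Section~\ref{sec:main}. Section~\ref{sec:orders} constructs the decoding orders, and Section~\ref{sec:codes} assembles them into codes. Section~\ref{sec:degree} treats the channel-independent order by decreasing degree, and Section~\ref{sec:concl} lists what remains open. Two lemmas on RM codes are proved in the Appendix.

\section{Main Results for SC Decoding with Reordering}\label{sec:main}

Let $M=2^m$ and $[m]=\{1,\dots,m\}$. Index the columns of $G_M$ by the points of $\F_2^m$, so that its rows are the evaluation vectors of the monomials $x^a=\prod_{i\in a}x_i$, $a\subseteq[m]$. We identify $a$ with $x^a$. For a set $A$ of monomials, let $\cC(A)$ be their span. This is the code obtained from Ar{\i}kan's encoder by freezing to zero all the bits outside $A$. The code $\RM(r,m)$ is spanned by the monomials of degree at most $r$.

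An \emph{order} is a list $(a_1,\dots,a_M)$ of all the monomials. Suppose that $\sum_i u_ix^{a_i}$ is sent over the $\BEC(z)$. We denote by $Z_i(z)$ the probability that $u_i$ is not determined by the channel output together with $u_1,\dots,u_{i-1}$. The SC decoder for this order recovers $u_1,u_2,\dots$ in turn, and fails if an unfrozen bit is not determined when its turn comes. For $m=1$, the order $(x_1,1)$ gives Ar{\i}kan's pair $Z_1=2z-z^2$, $Z_2=z^2$.

\subsection{Sharp Orders}

\begin{defi}[Sharp order]\label{def:sharp}
An order is \emph{$\eta$-sharp at $z$} if $\{1,\dots,M\}$ splits into three consecutive intervals $I_0,I_*,I_1$ such that $|I_*|\le 2M^{1/2+2\eta}$ and
\[
\sum_{i\in I_0}\bigl(1-Z_i(z)\bigr)\le e^{-M^{\eta/5}},\qquad
\sum_{i\in I_1}Z_i(z)\le e^{-M^{\eta/5}}.
\]
\end{defi}

\begin{teo}[Existence of sharp orders]\label{teo:orders}
For all $\eta\in(0,1/8]$ and $\rho\in(0,1/2)$ there is $m_0$ with the following property. For every $m\ge m_0$ and every $z\in[\rho,1-\rho]$, some order of the rows of $G_M$ is $\eta$-sharp at $z$.
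\end{teo}

The proof describes the order explicitly in terms of $z$.

\subsection{Scaling Exponent}

\begin{teo}[Rate, error probability, and complexity]\label{teo:codes}
For every $\delta\in(0,3/8]$ there is a constant $\kappa$ with the following property. Let $\varepsilon\in(0,1)$, $N=2^n$, $P_e\in(0,1/2]$, and $\Lambda=\ln(2N/P_e)$. Then there are a set $A$ of rows of $G_N$ and an order such that:
\begin{enumerate}
\item the rate $R=|A|/N$ satisfies
\begin{equation}\label{eq:rate}
R\ge 1-\varepsilon-\kappa\Lambda^{\kappa}N^{-1/2+\delta};
\end{equation}
\item over the $\BEC(\varepsilon)$, SC decoding of $\cC(A)$ in this order fails with probability at most $P_e$;
\item $\cC(A)$ can be encoded, and decoded with this failure probability, using at most $\kappa N\min\{1+\ln\Lambda,\,1+n\}$ operations.
\end{enumerate}
\end{teo}

\begin{cor}[Scaling exponent]\label{cor:scaling}
Over the $\BEC(\varepsilon)$, codes spanned by rows of $G_N$ achieve each of the following under reordered SC decoding.
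\begin{enumerate}
\item For every $\mu>2$: gap to capacity $O(N^{-1/\mu})$, error probability $1/N$, and complexity $O(N\log\log N)$.
\item For every $\mu>2$ and some $\pi=\pi(\mu)>0$: gap $O(N^{-1/\mu})$, error probability $e^{-N^{\pi}}$, and complexity $O(N\log N)$.
\item For every function $g(N)\to\infty$: gap at most $N^{-1/2+o(1)}$, error probability $1/N$, and complexity $O(g(N)N\log\log N)$.
\end{enumerate}
\end{cor}

\begin{proof}
For the first two claims, take $\delta<1/2-1/\mu$. In the second, take also $\pi$ with $\kappa\pi<1/2-1/\mu-\delta$. For the third, let $\delta\to0$ slowly enough that $\kappa\le\min\{g(N),\ln\ln N\}$.
\end{proof}

In words, the infimum of the scaling exponent over all frozen sets and all decoding orders for $G_N$ is $2$, which is also the infimum over all codes.

\section{Proof of the Existence of Sharp Orders}\label{sec:orders}

The argument has an \emph{Anchor} step, which concerns RM codes (Section~\ref{sub:anchor}), and a \emph{Split} step, which is a correlation inequality (Section~\ref{sub:split}). They are combined in Section~\ref{sub:ladder}, and Theorem~\ref{teo:orders} is deduced in Section~\ref{sub:proof1}.

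\subsection{Equivocation and Redundancy}

Let $\cC$ be a binary linear code of length $M$ and dimension $k$. For a set $E$ of positions, let $\nu(\cC,E)$ be the dimension of the subcode supported in $E$. Let $E_z$ contain each position independently with probability $z$, and define
\[
H_{\cC}(z)=\E\,\nu(\cC,E_z),\qquad \Psi_{\cC}(z)=H_{\cC^{\perp}}(1-z).
\]
The function $H_\cC$ is nondecreasing and $\Psi_\cC$ is nonincreasing. If the projection of $\cC$ on $E^c$ has dimension $s$, then $\nu(\cC,E)=k-s$ and $\nu(\cC^\perp,E^c)=|E^c|-s$. Therefore,
\begin{equation}\label{eq:dual}
\Psi_{\cC}(z)=H_{\cC}(z)-k+(1-z)M.
\end{equation}
For a set $A$ of monomials, we write $H_A$ and $\Psi_A$ for $H_{\cC(A)}$ and $\Psi_{\cC(A)}$.

\begin{lemma}[From codes to orders]\label{lm:tails}
Fix an order, let $0\le s\le M$, and put $A=\{a_{s+1},\dots,a_M\}$. Then
\[
\sum_{i>s}Z_i(z)=H_A(z),\qquad \sum_{i\le s}\bigl(1-Z_i(z)\bigr)=\Psi_A(z).
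\]
In particular, $\sum_{i=1}^M Z_i(z)=Mz$.
\end{lemma}

\begin{proof}
Let $\cC_i$ be the span of $a_i,\dots,a_M$. The bit $u_i$ is undetermined exactly when some word of $\cC_i\setminus\cC_{i+1}$ is supported in the erased set. Hence $Z_i=H_{\cC_i}-H_{\cC_{i+1}}$. Summing gives the first identity, and $s=0$ gives the last. The second identity follows from these two and \eqref{eq:dual}.
\end{proof}

\subsection{Anchor Step: Reed--Muller Codes}\label{sub:anchor}

The following result is quoted from \cite[Theorem 3.1]{rmbec}.

\begin{known}
Fix $\xi\in(0,1/2)$. Let $p^*_{m,r}(\xi)$ be the largest erasure probability at which $\RM(r,m)$ has MAP block error probability at most $\xi$, and let $R_{m,r}$ be the rate of this code. Along every sequence with $m\to\infty$ whose rates converge to a limit in $(0,1)$,
\[
1-R_{m,r}-p^*_{m,r}(\xi)=M^{-1/2+o(1)}.
\]
\end{known}

We need much smaller error probabilities, on both sides of the transition. They follow from the scarcity of light codewords. The next lemma is essentially known \cite{klp,bitblock}.

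\begin{lemma}[Few light codewords]\label{lm:light}
Fix $\rho,\zeta\in(0,1/2)$. As $m\to\infty$, an RM code of rate in $[\rho,1-\rho]$ has at most $2^{o(w)}$ nonzero codewords of weight at most $w$, uniformly over the code and over $w\le M^{1-\zeta}$.
\end{lemma}

\begin{lemma}[Two-sided transition]\label{lm:anchor}
Fix $\eta\in(0,1/8]$ and $\rho\in(0,1/2)$, and put $\gamma=M^{-1/2+\eta}$. For $m$ large enough, every RM code $\cC$ of length $M$ and rate $R\in[\rho,1-\rho]$ satisfies
\[
H_\cC(1-R-\gamma)\le e^{-M^{\eta/2}},\qquad
\Psi_\cC(1-R+\gamma)\le e^{-M^{\eta/2}}.
\]
\end{lemma}

Lemmas~\ref{lm:light} and \ref{lm:anchor} are proved in Appendices~\ref{app:light} and \ref{app:anchor}, respectively.

\subsection{Split Step: Correlation Inequality}\label{sub:split}

The \emph{Plotkin sum} of two linear codes $\cC_0,\cC_1$ of equal length is
\[
\cC=\{(u+v,u):v\in\cC_0,\ u\in\cC_1\}.
\]
If $A_0$ and $A_1$ are sets of monomials in $x_1,\dots,x_{j-1}$, the Plotkin sum of $\cC(A_0)$ and $\cC(A_1)$ is $\cC(x_jA_0\cup A_1)$.

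\begin{lemma}[Splitting the erasures]\label{lm:split}
Let $\cC$ be the Plotkin sum of $\cC_0$ and $\cC_1$. For every $d$ with $0\le d\le z(1-z)$,
\begin{align}
H_\cC(z)&\le H_{\cC_0}(z+d)+H_{\cC_1}(z-d),\label{eq:splitH}\\
\Psi_\cC(z)&\le \Psi_{\cC_0}(z+d)+\Psi_{\cC_1}(z-d).\label{eq:splitP}
\end{align}
\end{lemma}

\begin{proof}
The subcodes supported in two sets $E$ and $E'$ intersect in the subcode supported in $E\cap E'$, and their sum is supported in $E\cup E'$. Thus $\nu$ is supermodular:
\begin{equation}\label{eq:super}
\nu(\cC,E\cup E')+\nu(\cC,E\cap E')\ge\nu(\cC,E)+\nu(\cC,E').
\end{equation}
Pair each position in the first half of the block with the corresponding position in the second half. Let $Q_d$ be the law of the two erasure indicators of a pair given by
\[
Q_d(11)=z-d,\quad Q_d(10)=Q_d(01)=d,\quad Q_d(00)=1-z-d.
\]
Independent erasures correspond to $d_0=z(1-z)$.

Change the law of one pair from $Q_{d_0}$ to $Q_d$, keeping the pairs independent. Conditionally on the other pairs, the mean of $\nu$ changes by
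\[
(d_0-d)\,(\nu_{11}+\nu_{00}-\nu_{10}-\nu_{01}),
\]
where $\nu_{ab}$ is the value of $\nu$ when this pair has indicators $ab$. The change is nonnegative by \eqref{eq:super}. (This is the usual argument for the supermodular order \cite{mullerstoyan}.) Treating the pairs one at a time, we obtain $H_\cC(z)\le\E\,\nu(\cC,E)$, where all the pairs of $E$ are independent with law $Q_d$.

Let $E'$ and $E''$ be the two halves of $E$. If $(u+v,u)$ is supported in $E$, then $v$ is supported in $E'\cup E''$. If moreover $v=0$, then $u$ is supported in $E'\cap E''$. By rank--nullity,
\[
\nu(\cC,E)\le\nu(\cC_0,E'\cup E'')+\nu(\cC_1,E'\cap E'').
\]
The sets $E'\cup E''$ and $E'\cap E''$ are i.i.d.\ erasure patterns with parameters $z+d$ and $z-d$, respectively. This proves \eqref{eq:splitH}. By \eqref{eq:dual}, the two sides of \eqref{eq:splitP} differ from those of \eqref{eq:splitH} by the same amount.
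\end{proof}

The choice $d=z(1-z)$ is Ar{\i}kan's step. The point of the lemma is that every smaller $d\ge0$ is also allowed, with no error term.

\subsection{Plotkin Ladders}\label{sub:ladder}

Fix $\eta\in(0,1/8]$ and set $\ell=\lceil(1/2+2\eta)m\rceil$. A \emph{ladder} specifies a degree $r_j$ and a sign $s_j\in\{+1,-1\}$ for each $j=\ell+1,\dots,m$. Let $P_j$ be the set of monomials of degree at most $r_j$ in $x_1,\dots,x_{j-1}$, so that $\cC(P_j)=\RM(r_j,j-1)$.

Given a \emph{core}, that is, a set $K$ of monomials in $x_1,\dots,x_\ell$, define $A_\ell=K$ and
\begin{equation}\label{eq:ladder}
A_j=\begin{cases}x_jP_j\cup A_{j-1}&\text{if }s_j=+1,\\ x_jA_{j-1}\cup P_j&\text{if }s_j=-1.\end{cases}
\end{equation}
We write $A(K)=A_m$. Given $z$, define also
\begin{equation}\label{eq:zj}
y_j=1-\frac{|P_j|}{2^{j-1}},\qquad z_m=z,\qquad z_{j-1}=2z_j-y_j.
\end{equation}
Here $y_j$ is the erasure probability at which the $j$-th RM code is at capacity, and $z_{j-1}$ is what remains for the other half. The ladder is \emph{$\rho$-admissible for $z$} if all the $y_j$ and $z_j$ lie in $[\rho,1-\rho]$ and
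\begin{equation}\label{eq:adm}
\frac1m\le s_j(y_j-z_j)\le\frac{\rho}{4},\qquad \ell<j\le m.
\end{equation}

\begin{lemma}[Reduction to the core]\label{lm:ladder}
Fix $\eta\in(0,1/8]$ and $\rho\in(0,1/2)$. For $m$ large enough, every ladder that is $\rho$-admissible for $z$ and every core $K$ satisfy
\begin{align*}
H_{A(K)}(z)&\le H_K(z_\ell+3M^{-\eta})+m\,e^{-M^{\eta/4}},\\
\Psi_{A(K)}(z)&\le \Psi_K(z_\ell-3M^{-\eta})+m\,e^{-M^{\eta/4}}.
\end{align*}
\end{lemma}

\begin{proof}
We move each RM code slightly away from its threshold and let the core absorb the difference. Put $\gamma_j=2^{-(j-1)(1/2-\eta)}$, and note that $\gamma_j\le M^{-3/16}\le M^{-\eta}$. Define
\[
y'_j=y_j-\gamma_j,\qquad z'_m=z,\qquad z'_{j-1}=2z'_j-y'_j.
\]
For $\ell\le j\le m$ we have
\[
2^j\,|z'_j-z_j|=\sum_{i=j+1}^m2^{i-1}\gamma_i\le3M^{1/2+\eta}.
\]
Since $2^j\ge M^{1/2+2\eta}$, it follows that $|z'_j-z_j|\le3M^{-\eta}$. By \eqref{eq:adm}, for large $m$ the number $d_j=s_j(y'_j-z'_j)$ satisfies
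\[
0\le d_j\le\rho/3\le z'_j(1-z'_j).
\]
Apply \eqref{eq:splitH} to \eqref{eq:ladder} with $d=d_j$. For either value of $s_j$, it gives
\[
H_{A_j}(z'_j)\le H_{P_j}(y'_j)+H_{A_{j-1}}(z'_{j-1}).
\]
The code $\cC(P_j)$ has length $2^{j-1}\ge\sqrt M$, so Lemma~\ref{lm:anchor} yields $H_{P_j}(y'_j)\le e^{-M^{\eta/4}}$. Summing over $j$ and using the monotonicity of $H_K$ proves the first bound. The second is obtained in the same way from \eqref{eq:splitP}, with $y'_j=y_j+\gamma_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:orders}}\label{sub:proof1}

\begin{proof}
Let $\tau=\ell^{-1/2}$. For $j>\ell$, the rates of consecutive RM codes of length $2^{j-1}$ differ by at most $(j-1)^{-1/2}\le\tau$. We can therefore build a ladder for $j=m,m-1,\dots,\ell+1$ as follows. Set $s_j=+1$ if $z_j\ge z$, and $s_j=-1$ otherwise. Then take the smallest $r_j$ for which
\[
\tau\le s_j(y_j-z_j)\le2\tau.
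\]
By \eqref{eq:zj}, each step moves $z_j$ by at most $2\tau$, downwards if $z_j\ge z$ and upwards otherwise. Hence $|z_j-z|\le2\tau$ and $|y_j-z|\le4\tau$ for all $j$. For large $m$, the construction is well defined and the ladder is $(\rho/2)$-admissible for $z$.

Let $A^-=A(\emptyset)$, and let $A^+=A(K)$ where $K$ contains all the monomials in $x_1,\dots,x_\ell$. Then $A^-\subset A^+$ and
\[
|A^+\setminus A^-|=2^\ell\le2M^{1/2+2\eta}.
\]
The zero code has $H\equiv0$ and the whole space has $\Psi\equiv0$. By Lemma~\ref{lm:ladder}, both $H_{A^-}(z)$ and $\Psi_{A^+}(z)$ are at most $me^{-M^{\eta/4}}\le e^{-M^{\eta/5}}$.

List first the monomials outside $A^+$, then those in $A^+\setminus A^-$, and last those in $A^-$, each group in lexicographic order. By Lemma~\ref{lm:tails}, this order is $\eta$-sharp at $z$.
\end{proof}

\section{Proof of the Bounds on Rate, Error Probability, and Complexity}\label{sec:codes}

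Throughout this section,
\[
\eta=\delta/3,\quad \beta=\lceil3/\eta\rceil,\quad \rho=2^{-15\beta},\quad \lambda=2^{-1/2+\delta}.
\]
Define
\[
L(z)=\ln\frac{1}{z(1-z)},\qquad \varphi(z)=L(z)^{-\beta}\le1,
\]
with $\varphi(0)=\varphi(1)=0$. Fix $m$ large enough that Theorem~\ref{teo:orders} applies and $3M^{-\eta}\le\varphi(\rho)$. All these constants depend only on $\delta$. Finally, let $\theta=P_e/N$, so that $\Lambda=\ln(2/\theta)$.

\subsection{The Code and the Decoder}

We build a rooted tree. A node carries a depth $t$ and an erasure probability $z$, and stands for a multilinear polynomial $f(x_{t+1},\dots,x_n)$. The root has $t=0$ and $z=\varepsilon$. At each node, apply the first of the following rules whose condition holds.
\begin{enumerate}
\item If $z\le\theta$, the node is an \emph{information leaf}.
\item If $z\ge1-\theta$ or $t>n-m$, the node is a \emph{frozen leaf}.
\item If $z\in[\rho,1-\rho]$, put $k=m$ and take an order on the next $m$ variables that is $\eta$-sharp at $z$.
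\item Otherwise, put $k=1$ and take Ar{\i}kan's order $(x_{t+1},1)$.
\end{enumerate}
In the last two cases, let $(a_1,\dots,a_{2^k})$ be the chosen order and write
\begin{equation}\label{eq:expand}
f=\sum_{i=1}^{2^k}x^{a_i}f_i(x_{t+k+1},\dots,x_n).
\end{equation}
The $i$-th child stands for $f_i$, has depth $t+k$, and has erasure probability $Z_i(z)$.

The leaves partition the $N$ monomials, and a leaf of depth $t$ receives $2^{n-t}$ of them. Let $A$ be the set of monomials that belong to information leaves. Reading the leaves from left to right, with any order inside each leaf, gives the decoding order.

The encoder uses the message bits as the evaluation vectors of the polynomials at the information leaves, and sets the polynomials at the frozen leaves to zero. It then evaluates \eqref{eq:expand} from the leaves up to the root. This is a linear bijection onto $\cC(A)$.

The decoder of a node receives the evaluation vector of $f$ with some entries erased, and returns the complete vector. A frozen leaf returns zero. An information leaf returns its input, and declares a failure if that input contains an erasure. An internal node proceeds as follows for $i=1,\dots,2^k$:
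\begin{itemize}
\item For each $w\in\F_2^{n-t-k}$, it computes $f_i(w)$ from the unerased entries of $f(\cdot,w)$ and from $f_1(w),\dots,f_{i-1}(w)$. If these do not determine $f_i(w)$, it records an erasure.
\item It passes the resulting vector to the $i$-th child, which returns all the values of $f_i$.
\end{itemize}
At the end, it evaluates \eqref{eq:expand}. Each coefficient is obtained from the channel output and the earlier coefficients only. Hence SC decoding in the above order succeeds whenever this recursion does.

Whether $f_i(w)$ is erased depends only on the erasure pattern of $f(\cdot,w)$, and these patterns are independent for different $w$. By induction, the erasure pattern at a node with label $z$ is i.i.d.\ with parameter $z$.

\subsection{Contraction of the Potential}

\begin{lemma}[One step]\label{lm:potential}
At every internal node,
\[
2^{-k}\sum_{i=1}^{2^k}\varphi(Z_i(z))\le\lambda^k\varphi(z).
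\]
\end{lemma}

\begin{proof}
Suppose first that $k=m$ and $z\in[\rho,1-\rho]$. For $i\notin I_*$ we have $L(Z_i)\ge M^{\eta/5}$, and thus $\varphi(Z_i)\le M^{-\eta\beta/5}\le M^{-1/2}$. The left-hand side is therefore at most
\[
2M^{-1/2+2\eta}+M^{-1/2}\le3M^{-\eta}\lambda^m\le\lambda^m\varphi(\rho)\le\lambda^m\varphi(z).
\]
For Ar{\i}kan's step, the symmetry $z\leftrightarrow1-z$ allows us to assume that $z<\rho$. Then $L(z)\ge10\beta$, and
\begin{align*}
L(2z-z^2)&=L(z)-\ln\bigl((2-z)(1-z)\bigr)\ge L(z)-\ln2,\\
L(z^2)&=L(z)-\ln\bigl(z(1+z)\bigr)\ge1.9\,L(z).
\end{align*}
The left-hand side is at most $\varphi(z)$ times
\[
\tfrac12\Bigl((1-0.07/\beta)^{-\beta}+1.9^{-\beta}\Bigr)\le\tfrac12(1.08+0.3)<\lambda.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{teo:codes}}

\begin{proof}
Walk from the root to a leaf, choosing a uniformly random child at each step. A node of depth $t$ is visited with probability $2^{-t}$, which is the fraction of the monomials that lie below it. Let $T$ and $Z$ denote the current depth and erasure probability. By Lemma~\ref{lm:tails}, $Z$ is a martingale. By Lemma~\ref{lm:potential}, $\lambda^{-T}\varphi(Z)$ is a nonnegative supermartingale, and its initial value is at most $1$.

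Call a node \emph{open} if $\theta<z<1-\theta$. At an open node, $\varphi(z)\ge\Lambda^{-\beta}$. Stopping the walk at the first open node of depth at least $t$ gives
\begin{equation}\label{eq:open}
\PP(\text{some open node of depth}\ge t\text{ is visited})\le\Lambda^\beta\lambda^t.
\end{equation}

\emph{Rate.} Since $Z$ is a martingale, the walk ends with $Z\ge1-\theta$ with probability at most $\varepsilon/(1-\theta)\le\varepsilon+2\theta$. Every other frozen leaf is open and has depth larger than $n-m$. By \eqref{eq:open},
\[
1-R\le\varepsilon+2\theta+\Lambda^\beta\lambda^{n-m}\le\varepsilon+\frac1N+M\Lambda^\beta N^{-1/2+\delta},
\]
which implies \eqref{eq:rate}.

\emph{Error probability.} The inputs of the information leaves have at most $N$ entries in total, and each entry is erased with probability at most $\theta$. The decoder fails only if one of them is erased. This has probability at most $N\theta=P_e$.

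\emph{Complexity.} At an internal node of depth $t$, the encoder and the decoder solve $O(2^{n-t})$ linear systems of size at most $M$, which is a constant. The leaves cost $O(N)$ in total. Every internal node is open, so by \eqref{eq:open} the total cost is at most a constant times
\[
N+N\sum_{t=0}^{n-1}\min\{1,\Lambda^\beta\lambda^t\}=O\bigl(N\min\{1+\ln\Lambda,\,1+n\}\bigr).
\]
All the implied constants depend only on $\delta$.
\end{proof}

If the message is required to be the vector of unfrozen bits, as in \cite{arikan}, one application of $G_N=G_N^{-1}$ converts between that vector and the codeword in $O(N\log N)$ operations. The labels in the tree are integer polynomials in $\varepsilon$ of degree at most $N$. For fixed $\delta$, fixed rational $\varepsilon$, and $P_e=1/N$, the frozen set and the order can thus be computed exactly in time polynomial in $N$.

\section{Further Results for the Degree Order}\label{sec:degree}

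The orders of Theorem~\ref{teo:orders} depend on the channel. We now show that one fixed order is sharp at most erasure probabilities. Write $b\prec a$ if $|b|<|a|$, or if $|b|=|a|$ and $\sum_{i\in b}2^i<\sum_{i\in a}2^i$. The \emph{degree order} lists the monomials from the largest to the smallest with respect to $\prec$. Up to the rule for breaking ties, this is the order studied in \cite{abbeye}.

\begin{teo}[Speed of polarization in the degree order]\label{teo:degree}
For every $\eta\in(0,1/8]$, the Lebesgue measure of the set of $z\in(0,1)$ at which the degree order is not $\eta$-sharp tends to $0$ as $m\to\infty$.
\end{teo}

\begin{proof}
Let $z$ be uniform on $(0,1)$, and let $a$ be the $\lceil(1-z)M\rceil$-th smallest monomial. Then $a$ is a uniformly random subset of $[m]$. Put $e_j=|a\cap[j]|$, and let $R_j(r)$ be the rate of $\RM(r,j)$.

Fix $B>0$. By Kolmogorov's inequality, with probability at least $1-1/(4B^2)$ we have
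\begin{equation}\label{eq:central}
|e_j-j/2|\le B\sqrt m,\qquad \ell\le j\le m.
\end{equation}
Assume \eqref{eq:central}. By the de Moivre--Laplace theorem, there are $\rho,c>0$, depending only on $B$, such that for large $m$, $\ell\le j\le m$, and $|r-e_j|\le2$,
\begin{equation}\label{eq:layers}
\rho\le R_j(r)\le1-\rho,\quad
\frac{c}{\sqrt m}\le R_j(r)-R_j(r-1)\le\frac{2}{\sqrt m}.
\end{equation}

Let $A_j=\{b\subseteq[j]:b\preceq a\cap[j]\}$. Separating the monomials according to whether they contain $x_j$ shows that these sets obey \eqref{eq:ladder}, with
\[
(s_j,r_j)=\begin{cases}(+1,\ e_{j-1}-2)&\text{if }j\notin a,\\(-1,\ e_{j-1}+1)&\text{if }j\in a.\end{cases}
\]
By \eqref{eq:zj}, the difference $|A_j|-(1-z_j)2^j$ does not depend on $j$, and it lies in $[0,1)$. Consequently,
\begin{equation}\label{eq:between}
R_j(e_j-1)<1-z_j\le R_j(e_j).
\end{equation}
Since $y_j-z_j=(y_j-z_{j-1})/2$, relations \eqref{eq:layers} and \eqref{eq:between} give
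\[
\frac{c}{2\sqrt m}\le s_j(y_j-z_j)\le\frac{2}{\sqrt m}.
\]
So the ladder is $\rho$-admissible for $z$ when $m$ is large.

Condition on $a\setminus[\ell]$ and $e_\ell$, which determine both the ladder and the event \eqref{eq:central}. The monomials with these data form an interval $J$ for $\prec$, with $|J|\le2^\ell$. Moreover, $1-z_\ell$ is conditionally uniform on the interval given by \eqref{eq:between} for $j=\ell$, whose length is at least $c/\sqrt m$. With conditional probability $1-o(1)$, it is therefore at distance at least $4M^{-\eta}$ from both endpoints.

Let $K^-$ and $K^+$ be the cores that span $\RM(e_\ell-1,\ell)$ and $\RM(e_\ell,\ell)$. Then $A(K^-)$ is the set of monomials that precede $J$ with respect to $\prec$, and $A(K^+)=A(K^-)\cup J$. Since $2^{-\ell(1/2-\eta)}\le M^{-\eta}$, Lemma~\ref{lm:anchor} bounds both $H_{K^-}(z_\ell+3M^{-\eta})$ and $\Psi_{K^+}(z_\ell-3M^{-\eta})$ by $e^{-M^{\eta/4}}$. By Lemma~\ref{lm:ladder}, both $H_{A(K^-)}(z)$ and $\Psi_{A(K^+)}(z)$ are at most $(m+1)e^{-M^{\eta/4}}$. By Lemma~\ref{lm:tails}, the degree order is $\eta$-sharp at $z$.

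The exceptional set thus has measure at most $1/(4B^2)+o(1)$, and $B$ is arbitrary.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Over the BEC, the suboptimal scaling of polar codes comes from the order in which the rows of $G_N$ are decoded and the frozen set that goes with it. The matrix itself supports every exponent above $2$, with an SC decoder that keeps a single path.

The result is asymptotic. The constant $\kappa$ is very large, and it depends on the $o(1)$ term in Theorem~A. We do not know whether a single row permutation of a fixed Kronecker power, used at every node, can have an exponent arbitrarily close to $2$. The exceptional set in Theorem~\ref{teo:degree} prevents us from concluding this for the degree order.

The main open problem is the extension to other binary-input symmetric channels. Theorem~A concerns erasures only. Lemma~\ref{lm:split} also relies on erasures, because a positive correlation between them is what makes the amount of polarization adjustable.

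\appendices

\section{Proof of Lemma~\ref{lm:light}}\label{app:light}

\begin{proof}
We use the derivative method of \cite{klp}. Since the rate lies in $[\rho,1-\rho]$, the degree is $r=m/2+O(\sqrt m)$. We may assume that $w$ is at least the minimum distance $2^{m-r}=M^{1/2-o(1)}$. Put $k=\lfloor\log_2(M/w)\rfloor-2$, so that
\[
2^kw/M\le1/4,\qquad 2^{m-k}\le8w,\qquad k\ge\zeta m-3.
\]
For $y=(y_1,\dots,y_k)\in(\F_2^m)^k$, define
\[
D_yf(x)=\sum_{S\subseteq[k]}f\Bigl(x+\sum_{i\in S}y_i\Bigr).
\]
Let $f$ be a codeword of weight at most $w$, and choose $y$ uniformly at random. For $S\ne\emptyset$, the argument of $f$ is uniform. Hence, for each $x$, we have $D_yf(x)=f(x)$ with probability at least $3/4$. By Hoeffding's inequality, the majority of $t=8m+1$ independent copies differs from $f(x)$ with probability at most $e^{-m}<1/M$. So there are $t$ tuples $y$ such that $f$ is the pointwise majority of the corresponding functions $D_yf$.

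If $y_1,\dots,y_k$ are linearly dependent, then $D_yf=0$. Otherwise, $D_yf$ has degree at most $r-k$ and is invariant under translation by their span. It then belongs to a space that depends only on $y$ and has dimension
\[
b=\sum_{i\le r-k}\binom{m-k}{i}\le2^{m-k}e^{-2\zeta^2m/9}\le8w\,e^{-2\zeta^2m/9}.
\]
Here we used Hoeffding's inequality and the fact that $(m-k)/2-(r-k)\ge\zeta m/3$ for large $m$. The number of possible $f$ is therefore at most $2^{t(km+b)}=2^{o(w)}$.
\end{proof}

\section{Proof of Lemma~\ref{lm:anchor}}\label{app:anchor}

\begin{proof}
Let $\zeta=\eta/4$ and $p=p^*_{m,r}(1/4)$. For large $m$, every RM code with rate $R\in[\rho,1-\rho]$ satisfies
\begin{equation}\label{eq:pstar}
0\le1-R-p\le M^{-1/2+\zeta}.
\end{equation}
Indeed, an infinite family of counterexamples would contain a subsequence with convergent rates, contradicting Theorem~A.

Let $\nu=\nu(\cC,E_p)$. If $\nu\ge1$, any decoder errs with probability at least $1/2$, so $\PP(\nu=0)\ge1/2$. Changing one erasure indicator changes $\nu$ by at most $1$. McDiarmid's inequality for the lower tail gives $\E\,\nu\le\sqrt M$, and the one for the upper tail then gives
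\begin{equation}\label{eq:nubig}
\PP\bigl(\nu>2M^{1/2+\zeta}\bigr)\le e^{-2M^{2\zeta}}.
\end{equation}
Next, $p\le1-\rho$ and the minimum distance is $d_{\min}=M^{1/2-o(1)}$. By Lemma~\ref{lm:light}, the probability that $E_p$ supports a nonzero codeword of weight at most $M^{1-\zeta}$ is at most
\begin{equation}\label{eq:nolight}
\sum_{d_{\min}\le w\le M^{1-\zeta}}2^{o(w)}(1-\rho)^w\le e^{-M^{1/3}}.
\end{equation}

Let $z=1-R-\gamma$. We obtain $E_z$ from $E_p$ by keeping each element independently with probability $z/p$. By \eqref{eq:pstar}, $z/p\le1-\gamma/2$ for large $m$. Suppose that neither of the events in \eqref{eq:nubig} and \eqref{eq:nolight} occurs. Then $E_p$ supports at most $2^{2M^{1/2+\zeta}}$ nonzero codewords. Each of them is still supported in $E_z$ with probability at most
\[
e^{-\gamma M^{1-\zeta}/2}=e^{-M^{1/2+3\zeta}/2}.
\]
By the union bound, $\PP(\nu(\cC,E_z)>0)\le3e^{-2M^{2\zeta}}$ for large $m$. Since $\nu(\cC,E_z)\le M$, we conclude that $H_\cC(z)\le e^{-M^{2\zeta}}=e^{-M^{\eta/2}}$.

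Finally, $\cC^\perp$ is an RM code of rate $1-R$, and $\Psi_\cC(1-R+\gamma)=H_{\cC^\perp}(R-\gamma)$. The second bound is thus the first one applied to $\cC^\perp$.
\end{proof}

\end{document}
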